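\documentclass{amsart}
\usepackage{amsmath}
\usepackage{amsthm}
\usepackage{amssymb}
\usepackage{hyperref}

\newcommand{\A}{{\mathcal A}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\HP}{{\mathbb H}P}
\newcommand{\Mm}{{\mathcal M}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\Uu}{{\mathcal U}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Ext}{\operatorname{Ext}\nolimits}
\newcommand{\Hom}{\operatorname{Hom}\nolimits}
\newcommand{\Sq}{\operatorname{Sq}\nolimits}
\newcommand{\pcom}{^\wedge_p}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{introtheorem}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

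\title[Self-maps of quaternionic projective spaces]
{Self-maps of quaternionic projective spaces and the Feder--Gitler conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{55S36 (primary), 55R37, 55T15 (secondary)}
\keywords{Quaternionic projective space, classifying space, Feder--Gitler conjecture}

\begin{abstract}
In this paper we prove the Feder--Gitler conjecture on the degrees of self-maps of $\HP^n$ at every odd prime and for
every $n$. At the prime $2$ we obtain it up to a factor of $4$ in the degree, and with no loss when the binary expansion
of $n$ begins with $10$. It follows that the conjecture holds for all odd degrees, and that it holds in full for
infinitely many $n$.
\end{abstract}

\maketitle

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Introduction}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

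The degree of a self-map of the quaternionic projective space $\HP^n$ is the integer by which it acts on $H^4(\HP^n;\Z)$.
Sullivan \cite{Su} showed that every odd square is the degree of a self-map of $\HP^\infty = BS^3$. Shortly afterwards,
Feder and Gitler \cite{FG} used $K$--theory to prove that the degree $k$ of a self-map of $\HP^n$ satisfies the congruences
\begin{equation*}
\prod_{i=0}^{m-1} (k-i^2) \equiv 0 \quad
\begin{cases} \bmod\ (2m)! & \text{if $m$ is even,} \\ \bmod\ (2m)!/2 & \text{if $m$ is odd,} \end{cases}
\tag{$C_m$}
\end{equation*}
for $1 \leq m \leq n$. The Feder--Gitler conjecture states the converse: every integer that satisfies $C_1, \ldots, C_n$
is the degree of a self-map of $\HP^n$. Equivalently, $K$--theory decides which classes are second Chern classes of
quaternionic line bundles over $\HP^n$.

The conjecture was proved for $n=2$ by Arkowitz and Curjel \cite{AC}, for $n=3$ by McGibbon \cite{M2}, and for $n=4,5$ in
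work of Granja \cite{Gr} and of Gon\c{c}alves and Spreafico \cite{GS}. McGibbon \cite{M1} also established a stable
analogue. The obstruction to passing from $\HP^{n-1}$ to $\HP^n$ lies in $\pi_{4n-2}(S^3)$, and the known cases depend on
explicit information about this group. We are not aware of any $n \geq 6$ for which the conjecture had been decided.
The problem can be studied one prime at a time, and our first result settles it at all odd primes.

\begin{introtheorem}
Let $p$ be an odd prime and $n \geq 1$. If $k$ satisfies $C_1, \ldots, C_n$, then there is a map
$\HP^n \to (\HP^\infty)\pcom$ of degree $k$.
\end{introtheorem}

Our method bears some resemblance to the work of Cantarero, Castellana and Morales \cite{CCM} on vector bundles over
classifying spaces of $p$--local finite groups. There, too, $K$--theory presents no obstruction, while the unstable
obstruction groups are out of reach. They work on the Sylow subgroup, where representations are available, and add many
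copies of one representation. This makes the finitely many relevant obstructions vanish without computing them.
Invariance under fusion is what carries the construction from the Sylow subgroup to the whole space.

In our argument, the normalizer of the maximal torus plays a role like that of the Sylow subgroup. The rank of our bundle
cannot be changed, so the copies of the representation are added in the source instead. We describe a skeleton as the
sphere bundle of a sum of many copies of one representation, and show that after composing with the $p$th power map of the
torus each summand removes one obstruction. This use of power maps, one summand at a time, is borrowed from the work of
Stolz \cite{St} and Meyer \cite{Me} on equivariant maps between spheres. At odd primes the main homotopy theoretic input
is Selick's theorem \cite{Se} on the exponent of $\pi_*(S^3)$.

The prime $2$ is harder, because the squaring map of the torus does not extend to $BS^3$. We run the induction on $BO(2)$,
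where it does extend, and replace Selick's theorem by the vanishing line of the unstable Adams spectral sequence of $S^3$.
We then pass to $BSO(3)$ using the splitting of Mitchell--Priddy \cite{MiP} and Lannes' functor \cite{L}, and finally
to $BS^3$.

\begin{introtheorem}
Let $j \geq 1$ and let $k$ be divisible by $2^{2j+1}$. Then there is a map $\HP^n \to (\HP^\infty)^\wedge_2$ of degree $k$
for every $n < 3 \cdot 2^{j-1}$.
\end{introtheorem}

For even $k$ and $2^j \leq n < 2^{j+1}$, the congruences require precisely that $2^{2j+1}$ divides $k$ at the prime $2$.
Assembling the primes gives the following theorem.

\begin{introtheorem}
Let $2^j \leq n < 2^{j+1}$ with $j \geq 1$, and let $k$ satisfy $C_1, \ldots, C_n$. Then $k$ is the degree of a self-map
of $\HP^n$ in each of the following cases.
\begin{enumerate}
\item $k$ is odd.
\item $n < 3 \cdot 2^{j-1}$.
\item $k$ is divisible by $2^{2j+3}$.
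\end{enumerate}
In particular, the Feder--Gitler conjecture holds for every $n$ whose binary expansion begins with $10$.
\end{introtheorem}

Thus the conjecture holds in full for $8 \leq n \leq 11$, for $16 \leq n \leq 23$, and so on. We do not prove the whole
conjecture. The cases left open are those in which $j \geq 2$, $3 \cdot 2^{j-1} \leq n < 2^{j+1}$, and the $2$--adic
valuation of $k$ is $2j+1$ or $2j+2$. In these cases we only show that $4k$ is a degree.

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Preliminaries on degrees and obstructions}
\label{section:preliminaries}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

In this section we reduce the problem to a single prime, rewrite the congruences, and record the form of obstruction
theory that we use.

We write $\Z_p$ for the $p$--adic integers, $\nu_p$ for the $p$--adic valuation, and $Y_p$ for $(\HP^\infty)\pcom$. Let
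$u \in H^4(\HP^\infty;\Z)$ be the generator that restricts to the square of a generator of $H^2(BS^1;\Z)$. A map $f$ from
$\HP^n$ to $\HP^\infty$ or to $Y_p$ has degree $k$ if $f^*u = ku$. By cellular approximation, the degrees of maps
$\HP^n \to \HP^\infty$ are the degrees of self-maps of $\HP^n$.

\begin{lemma}
\label{Arithmetic}
Let $k$ be an integer. If for every prime $p$ there is a map $\HP^n \to Y_p$ of degree $k$, then $k$ is the degree of a
self-map of $\HP^n$.
\end{lemma}

\begin{proof}
By Sullivan's arithmetic square \cite{Su}, $\HP^\infty$ is the homotopy pullback of
\[ \prod_p Y_p \longrightarrow K\Big(\Q \otimes \prod_p \Z_p, 4\Big) \longleftarrow K(\Q,4). \]
The given maps and the rational class $ku$ determine the same class in the middle term. Hence they come from a map
$\HP^n \to \HP^\infty$, which has degree $k$.
\end{proof}

For an odd prime $p$ and $j \geq 0$ we define
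\[ M_p(2j) = p^j(p+1), \qquad M_p(2j+1) = 2p^{j+1}. \]
The next lemma is the local form of the congruences (see also Granja \cite{Gr}).

\begin{lemma}
\label{Congruences}
Let $k \neq 0$ satisfy $C_1, \ldots, C_n$.
\begin{enumerate}
\item If $p$ is odd and $k$ is not a square in $\Z_p$, then $2n < M_p(\nu_p(k))$.
\item If $n \geq 2$ and $k$ is odd, then $k$ is the square of a unit of $\Z_2$.
\item If $n \geq 2^j$ and $k$ is even, then $\nu_2(k) \geq 2j+1$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1) we show that $C_m$ fails for $m = M_p(\nu_p(k))/2$. Since $k$ is not a square, we have
$\nu_p(k-i^2) = \min(\nu_p(k), 2\nu_p(i))$ for all $i$. Let $j = \lfloor \nu_p(k)/2 \rfloor$ and
$\sigma = 2\sum_{t=1}^j m/p^t$. If $\nu_p(k)$ is even, the product in $C_m$ has valuation $\sigma$ and $(2m)!$ has
valuation $\sigma+1$. If $\nu_p(k)$ is odd, these valuations are $\sigma+1$ and $\sigma+2$.

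Part (2) holds because $C_2$ gives $k \equiv 1$ modulo $8$. Part (3) is clear for $j=0$. For $j \geq 1$ we may assume
by induction that $\nu_2(k) \geq 2j-1$. Let $m = 2^j$. Then $\nu_2(k-i^2) = 2\nu_2(i)$ for $0<i<m$, so the product in $C_m$
has valuation $\nu_2(k) + 2(m-1-j)$. Since $\nu_2((2m)!) = 2m-1$, the claim follows.
\end{proof}

Given a map $A \to B$, we denote by $H^*(B,A)$ the cohomology of its mapping cylinder relative to $A$. We refer to the
composition of $A \to B$ with a map defined on $B$ as its restriction to $A$.

\begin{lemma}
\label{Chain}
Let $E_r \to \cdots \to E_0$ be a tower of principal fibrations whose fibres are products of Eilenberg--MacLane spaces of
$\F_p$. Let $A_r \to \cdots \to A_0 \to B$ be maps such that
\[ H^*(B,A_i;\F_p) \longrightarrow H^*(B,A_{i+1};\F_p) \]
is zero for $0 \leq i < r$. If the restriction of $g \colon B \to E_0$ to $A_0$ lifts to $E_r$, then $g$ lifts to $E_r$.
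\end{lemma}

\begin{proof}
Let $f \colon A_0 \to E_r$ be such a lift. Suppose that $g_i \colon B \to E_i$ is a lift of $g$ which agrees on $A_i$ with
the projection of $f$. The obstructions to lifting $g_i$ to $E_{i+1}$ compatibly with $f$ on $A_i$ lie in
$H^*(B,A_i;\F_p)$. Their images in $H^*(B,A_{i+1};\F_p)$ are the obstructions to lifting $g_i$ compatibly with $f$ on
$A_{i+1}$. These vanish, so $g_{i+1}$ exists.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Maps at odd primes}
\label{section:odd}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

Throughout this section $p$ is odd, $Y = Y_p$, and $P_dY$ is the $d$th Postnikov section of $Y$. Our goal is
Theorem \ref{theorem:odd}, which will follow from the inductive step in Proposition \ref{OddStep}. We use the following
theorem.

\begin{theorem}[\cite{Se}]
\label{Selick}
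For $i>3$, the $p$--primary component of $\pi_i(S^3)$ is annihilated by $p$.
\end{theorem}

Let $B$ be a simplicial $\Z_p$--module of type $K(\Z_p,2)$, so that $H^*(B;\Z_p) = \Z_p[y]$. The group
$\mu \subset \Z_p^\times$ of $(p-1)$st roots of unity acts on $B$. We use Sullivan's model \cite{Su}
\[ Y = \big( (B \times E\mu)/\{\pm 1\} \big)\pcom, \]
in which $u$ restricts to $y^2$. Multiplication by $\kappa \in \Z_p$ on $B$ induces a self-map of $Y$ of degree $\kappa^2$.
The group $\mu$ acts on $Y$ through $\mu/\{\pm 1\}$, and $\omega \in \mu$ acts by a map of degree $\omega^2$.

By an equivariant map defined on a $\mu$--space $X$ we mean a $\mu$--map defined on $X \times E\mu$. Consider the problem of
lifting an equivariant map $B \to P_{d-1}Y$ to $P_dY$ relative to a $\mu$--space $A$ over $B$, where $d>4$. The order of
$\mu$ is prime to $p$, and $\pi_dY$ is an $\F_p$--vector space by Theorem \ref{Selick}. So the obstruction lies in
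\[ O_d(B,A) = \Hom_\mu \big( H_{d+1}(B,A;\F_p), \pi_dY \big). \]
The reason for working equivariantly is that most of these groups vanish.

\begin{lemma}
\label{Weights}
Suppose that $H_*(B,A;\F_p)$ is concentrated in even degrees and that each $\omega \in \mu$ acts on $H_{2i}(B,A;\F_p)$ by
$\omega^i$. Then for $d>4$ the group $O_d(B,A)$ vanishes unless $d+1 \equiv 4$ modulo $2(p-1)$.
\end{lemma}

\begin{proof}
The element $\omega$ induces a self-map of $\Omega Y = (S^3)\pcom$ of degree $\omega^2$. Since $S^3$ is an H--space, this
map is multiplication by $\omega^2$ on all homotopy groups. Hence a nonzero equivariant homomorphism
$H_{2i}(B,A;\F_p) \to \pi_dY$ can only exist if $i \equiv 2$ modulo $p-1$.
\end{proof}

\begin{definition}
Let $k \in \Z_p$, and let $M>2$ be congruent to $2$ modulo $p-1$. A $(k,M)$--approximation is an equivariant map
$B \to P_{2M-2}Y$ that pulls $u$ back to $ky^2$.
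\end{definition}

\begin{lemma}
\label{OddBase}
There is a $(k,p+1)$--approximation for every $k \in \Z_p$. If $p$ divides $k$, there is a $(k,2p)$--approximation.
\end{lemma}

\begin{proof}
The first $p$--torsion in $\pi_*(S^3)$ occurs in degree $2p$, so $P_{2p}Y = K(\Z_p,4)$. The class $ky^2$ defines an
equivariant map to this space, which proves the first claim. The obstruction to lifting it to $P_{2p+1}Y$ is the pullback of
a class of positive degree in $H^*(K(\Z_p,4);\F_p)$. It vanishes when $p$ divides $k$, because multiplication by $p$ on
$K(\Z_p,4)$ is zero on reduced mod $p$ cohomology. By Lemma \ref{Weights} with $A$ empty, there are no further obstructions
to lifting to $P_{4p-2}Y$.
\end{proof}

\begin{proposition}
\label{OddStep}
If there is a $(k,M)$--approximation, then there is a $(p^2k,pM)$--approximation.
\end{proposition}

\begin{proof}
Let $[p] \colon B \to B$ be multiplication by $p$. Let $\Pi \to B$ be the path fibration and $\Pi' \to B$ its pullback along
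$[p]$. Both have fibre $K(\Z_p,1)$, which has the mod $p$ homology of a circle. Multiplying paths by $p$ gives an
equivariant map $\Pi \to \Pi'$ over $B$ which is multiplication by $p$ on the fibre.

For $0 \leq i \leq M$, let $A_i$ be the fibrewise join of $i$ copies of $\Pi$ and $M-i$ copies of $\Pi'$. Applying
$\Pi \to \Pi'$ in one coordinate at a time gives equivariant maps
\[ A_M \to A_{M-1} \to \cdots \to A_0 \to B. \]
The fibre of $A_i \to B$ has the mod $p$ homology of $S^{2M-1}$, and $\omega$ acts on its top homology by $\omega^M$. By the
Thom isomorphism, each pair $(B,A_i)$ satisfies the hypothesis of Lemma \ref{Weights}. The map $A_{i+1} \to A_i$ has degree
$p$ on the fibre, so it sends the mod $p$ Thom class to zero. Therefore $O_d(B,A_i) \to O_d(B,A_{i+1})$ is zero for all $d$.

Let $g$ be a $(k,M)$--approximation. The Euler class of $A_M \to B$ is $\pm y^M$, so $H^*(A_M;\F_p) = \F_p[y]/(y^M)$.
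This vanishes in degrees $\geq 2M$, hence the restriction of $g$ to $A_M$ lifts equivariantly to $Y$. Now $A_0$ is the
pullback of $A_M$ along $[p]$. So the restriction of $g_0 = g \circ [p]$ to $A_0$ has an equivariant lift
$f \colon A_0 \to Y$.

Set $d_i = 2M-2+2i(p-1)$. Suppose that $i<M$ and that $g_i \colon B \to P_{d_i}Y$ is an equivariant lift of $g_0$ which
agrees with $f$ on $A_i$. The obstruction to lifting it one stage further lies in $O_{d_i+1}(B,A_i)$, and it vanishes when
we replace $A_i$ by $A_{i+1}$. Since $M \equiv 2$ modulo $p-1$, Lemma \ref{Weights} shows that $O_d(B,A_{i+1})=0$ for
$d_i+1 < d \leq d_{i+1}$. Hence $g_{i+1}$ exists. Finally $d_M = 2pM-2$, and $g_M$ pulls $u$ back to $p^2ky^2$.
\end{proof}

\begin{theorem}
\label{theorem:odd}
Let $k \in \Z_p$. If $k$ is a square, or if $k \neq 0$ and $2n < M_p(\nu_p(k))$, then there is a map $\HP^n \to Y_p$ of
degree $k$. In particular, this holds for every integer $k$ that satisfies $C_1, \ldots, C_n$.
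\end{theorem}

\begin{proof}
Squares are degrees of self-maps of $Y$. In the other case let $M = M_p(\nu_p(k))$. By Lemma \ref{OddBase} and repeated
use of Proposition \ref{OddStep}, there is a $(k,M)$--approximation. Since $-1$ acts trivially on $Y$, it induces a map
$(B \times E\mu)/\{\pm 1\} \to P_{2M-2}Y$. The target is $p$--complete, so this map extends over $Y$. We obtain a map
$\HP^\infty \to P_{2M-2}Y$ that pulls $u$ back to $ku$. Its restriction to $\HP^n$ lifts to $Y$ because $4n \leq 2M-1$.
The last statement follows from Lemma \ref{Congruences}.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{An Adams tower for $BS^3$ at the prime $2$}
\label{section:tower}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

This section describes the tower that takes the place of the Postnikov tower when $p=2$. Here and in the next section
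$Y = Y_2$, and cohomology has coefficients in $\F_2$ unless otherwise stated. We write $\A$ for the Steenrod algebra,
$\Uu$ for the category of unstable modules, and $F(n)$ for the free unstable module on a class of degree $n$. The functors
$U$, $\Phi$, $\Omega$, $\Omega_1$ and $\overline{T}$ have their usual meaning (see Schwartz \cite{Sc}).

We have $H^*(Y) = U(\Mm)$, where $\Mm = \Phi^2F(1)$ is spanned by $u, u^2, u^4, \ldots$. Let $P_0 = F(4)/\A\Sq^1$, with
generator $\iota$, and let $K_1$ be the kernel of $P_0 \to \Mm$. For $s \geq 1$, let $P_s \to K_s$ be a minimal free cover
and $K_{s+1}$ its kernel.

The next statement is the theorem of Massey and Peterson \cite{MaP} (see also Harper--Miller \cite{HM}). It is obtained from
the tower of a minimal free resolution of $\Mm$, whose $s$th stage has $\pi_4 = \Z/2^{s+1}$, by pulling that stage back
along $K(\Z_2,4) \to K(\Z/2^{s+1},4)$. This removes the generators that belong to the $h_0$--tower.

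\begin{theorem}[\cite{MaP}]
\label{Tower}
The space $Y$ is the homotopy limit of a tower of principal fibrations $\cdots \to E_1 \to E_0 = K(\Z_2,4)$. The fibre of
$E_s \to E_{s-1}$ is a product with one factor $K(\F_2,t-s)$ for each generator of $P_s$ of degree $t$. The following hold
for a connected space $X$ of finite type, naturally in $X$.
\begin{enumerate}
\item[(a)] A map $g \colon X \to E_s$ determines a homomorphism $o(g) \colon K_{s+1} \to \Sigma^sH^*(X)$, which is zero if
and only if $g$ lifts to $E_{s+1}$.
\item[(b)] For $s \geq 1$, the group $\Hom_\Uu(P_s,\Sigma^sH^*(X))$ acts transitively on the homotopy classes of lifts to
$E_s$ of a given map to $E_{s-1}$, and
\[ o(\theta \cdot g) = o(g) + \theta_{|K_{s+1}}. \]
\item[(c)] If $\theta$ is the composition of $P_s \to P_{s-1}$ with a homomorphism $\phi \colon P_{s-1} \to \Sigma^sH^*(X)$,
then $\theta \cdot g$ and $g$ are homotopic as maps to $E_s$. When $s=1$, we require $\phi(\iota)$ to be the reduction of an
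integral class.
\end{enumerate}
\end{theorem}

We need the exact position of the vanishing line, together with one relation on its edge. The edge of the unstable Adams
spectral sequence of $S^3$ has been studied by Curtis \cite{Cu}. We deduce what we need from the stable theorem of
Adams \cite{Ad}.

\begin{lemma}
\label{Vanishing}
Let $i \geq 0$ and $n = 12i+6$. The modules $K_{4i+1}$, $K_{4i+2}$, $K_{4i+3}$ and $K_{4i+4}$ vanish in degrees below $n$,
$n+2$, $n+4$ and $n+7$, respectively. Moreover,
\[ \Sq^2 (K_{4i+1})^{n} \subseteq \Sq^1 (K_{4i+1})^{n+1}. \]
\end{lemma}

\begin{proof}
For an unstable module $N$, the rule $z \mapsto \Sq^{|z|}z$ defines a natural map from the even part of $N$ to the
$\Sq^1$--homology of $N$. The admissible basis shows that it is bijective when $N$ is free. For $P_0$ and for $\Mm$ it is
injective, with cokernel spanned by the bottom class. The long exact sequences in $\Sq^1$--homology then show inductively
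that it is bijective for every $K_s$. Hence, if $K_s$ vanishes below degree $n$, its $\Sq^1$--homology vanishes below
degree $2n$.

Since $\Omega\Mm = \Sigma^3\F_2$ and $\Omega_1\Mm=0$, the generators of $P_s$ of degree $t$ are dual to the unstable Adams
$E_2$--term of $S^3$ in filtration $s$ and in the positive stem $t-s-4$. In positive stems, the filtrations $1$, $2$, $3$,
$4$, $5$ of this $E_2$--term begin in stems $1$, $2$, $3$, $5$, $9$. The group in filtration $5$ and stem $9$ has order two,
and its generator suspends to $Ph_1$ (see the Curtis table in \cite[Section 3.3]{R}). This gives the bounds for
$K_1, \ldots, K_5$.

The inclusion in the statement is equivalent to the injectivity of multiplication by $h_1$ on
$\Hom(K_{4i+1},\Sigma^n\F_2)$. It holds for $i=0$ because $\Sq^2\Sq^2\iota = \Sq^3\Sq^1\iota = 0$, and for $i=1$ because
$h_1Ph_1 \neq 0$.

Now let $i \geq 1$ and assume both assertions about $K_{4i+1}$. By the first paragraph, $K_{4i+1}$ has a quotient $L$ which
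is free over $\A(0)$ and agrees with it in degrees $\leq 2n-2$. In this range of degrees, minimal resolutions in $\Uu$ agree
with minimal resolutions over $\A$. The range includes $n+14$, since $n \geq 18$. Theorem 2.1 of \cite{Ad} states that an
$\A(0)$--free module which vanishes below degree $n$ has $\Ext_\A^{r,t}=0$ for $t < n+T(r)$, where $T(r) = 2,4,7,12$ for
$r = 1,2,3,4$. This gives the bounds for $K_{4i+2}, \ldots, K_{4i+5}$.

It remains to show that $h_1$ is injective on $\Ext_\A^{4,n+12}(L,\F_2)$. There is a surjection from $L$ to a sum of copies
of $\Sigma^n\A(0)$ whose kernel is $\A(0)$--free and vanishes below degree $n+1$. By the same theorem, it induces a surjection
on $\Ext_\A^{4,n+12}$. The group $\Ext_\A^{4,12}(\A(0),\F_2)$ is generated by the class $v_1^4$. So every element of
$\Ext_\A^{4,n+12}(L,\F_2)$ has the form $v_1^4z$ with $z \in \Hom(L,\Sigma^n\F_2)$. Over $\A(1)$ it restricts to $\beta z$,
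where $\beta \in \Ext_{\A(1)}^{4,12}(\F_2,\F_2)$ is the periodicity class. If $z \neq 0$, then $h_1z \neq 0$ over $\A(1)$ by
the inductive hypothesis. Multiplication by $\beta$ is injective on $\Ext^1_{\A(1)}(L,\F_2)$ because $L$ is $\A(0)$--free.
Therefore $h_1\beta z \neq 0$, and so $h_1v_1^4z \neq 0$.
\end{proof}

\begin{corollary}
\label{Dimension}
The module $K_s$ vanishes below degree $3s+1$. Any map to $E_s$ from a complex of dimension at most $2s+3$ lifts to $Y$.
\end{corollary}

\begin{proof}
The first claim follows from Lemma \ref{Vanishing}. It implies that for $s'>s$, the obstructions to lifting from $E_{s'-1}$
to $E_{s'}$ lie in degrees at least $2s'+2 \geq 2s+4$.
\end{proof}

The following lemma will allow us to ignore obstructions that are supported on subgroups of order two.

\begin{lemma}
\label{Extension}
Let $N$ be an unstable module of finite type, and let $J$ be a direct summand of $\widetilde{H}^*(B\Z/2) \otimes N$. For
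every $s \geq 0$, any homomorphism $K_{s+1} \to J$ extends to $P_s$.
\end{lemma}

\begin{proof}
We may assume that $J = \widetilde{H}^*(B\Z/2) \otimes N$. Lannes' functor $\overline{T}$ is exact, preserves projectives and
commutes with $\Phi$ (see \cite{L} or \cite{Sc}). So $\overline{T}\Mm = \Phi^2F(0) = F(0)$, and
\[ \Ext_\Uu^r(\Mm,J) = \Ext_\Uu^r(F(0),N) = 0 \qquad \text{for } r \geq 1. \]
The module $P_0$ has a resolution by the modules $F(4+r)$ with differential $\Sq^1$. Since $J$ has no $\Sq^1$--homology,
$\Ext_\Uu^r(P_0,J)=0$ for $r \geq 1$. Hence $\Ext_\Uu^r(K_1,J)=0$ for $r \geq 1$. The obstruction to the extension lies in
$\Ext_\Uu^1(\Mm,J)$ if $s=0$, and in $\Ext_\Uu^s(K_1,J)$ otherwise.
\end{proof}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
\section{Maps at the prime $2$}
\label{section:two}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

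In this section we construct maps into the tower of Theorem \ref{Tower}, first from $BO(2)$, then from $BSO(3)$, and finally
from $BS^3$. The class of a map $X \to E_s$ is its projection to $E_0$, regarded as an element of $H^4(X;\Z_2)$.

Let $L_1 = \C$ be the standard representation of $O(2)$, and let $p_1$ be its Pontryagin class. Let
$\psi \colon O(2) \to O(2)$ be the homomorphism that squares rotations and fixes complex conjugation, and let
$L_2 = \psi^*L_1$. All the torsion in $H^*(BO(2);\Z)$ has order two. So for even $k$ we have $\psi^*(kp_1) = 4kp_1$, and
$kp_1$ is the restriction of the class with the same name on $BSO(3)$.

Restriction to the subgroup $D$ of diagonal matrices identifies $H^*(BO(2)) = \F_2[w_1,w_2]$ with the symmetric polynomials
in $H^*(BD) = \F_2[x,y]$. The Borel construction $A = S(ML_1)_{hO(2)}$ on the unit sphere of $M$ copies of $L_1$ has cohomology
$\F_2[w_1,w_2]/(w_2^M)$. It is not finite-dimensional, but the next lemma shows that it behaves like a skeleton of dimension
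$2M-2$.

\begin{lemma}
\label{Skeleton}
Let $M$ be a positive multiple of $4$ and $s = M-3$. Any map $g \colon BO(2) \to E_s$ can be modified, without changing its
projection to $E_{s-1}$, so that its restriction to $A = S(ML_1)_{hO(2)}$ lifts to $Y$.
\end{lemma}

\begin{proof}
A symmetric polynomial divisible by $y^M$ is divisible by $(xy)^M$. So there are exact sequences of unstable modules
\begin{gather*}
0 \to H^*(BO(2)) \to \F_2[x,y] \to Q \to 0, \\
0 \to H^*(A) \to \F_2[x,y]/(y^M) \to Q_M \to 0,
\end{gather*}
and the first maps onto the second. The module $Q$ has a basis of classes $[x^ay^c]$ with $a>c$, and $[x^ay^c] = [x^cy^a]$.
The image of $[x^ay^c]$ in $Q_M$ is zero when $a \geq M$. Hence $Q_M$ vanishes above degree $2M-3$, and in that degree only
$[x^{M-1}y^{M-2}]$ can have nonzero image.

The module $\widetilde{H}^*(BD)$ and its suspensions are of the type considered in Lemma \ref{Extension}. So $o(g)$ extends to
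a homomorphism $\widetilde{\theta} \colon P_s \to \Sigma^s\F_2[x,y]$, which induces
\[ z \colon K_s = P_s/K_{s+1} \longrightarrow \Sigma^sQ. \]
We claim that the composition of $z$ with $\Sigma^sQ \to \Sigma^sQ_M$ is zero. Write $s = 4i+1$, so that $12i+6 = s+2M-3$.
By Lemma \ref{Vanishing}, we only need to consider elements $b \in K_s$ of this degree, and for these $\Sq^2z(b)$ lies in the
image of $\Sq^1$.

Let $\varphi$ be the functional on $Q^{2M-1}$ given by the coefficient of $[x^My^{M-1}]$. It vanishes on the image of $\Sq^1$,
because the only basis element that could contribute is $[x^My^{M-2}]$, and both exponents are even. On $Q^{2M-3}$, the
composition $\varphi \circ \Sq^2$ can only be nonzero on two basis elements. Since $4$ divides $M$,
\begin{align*}
\varphi\big(\Sq^2[x^{M-1}y^{M-2}]\big) &= (M-1)(M-2) + \binom{M-2}{2} = 1, \\
\varphi\big(\Sq^2[x^My^{M-3}]\big) &= \binom{M-3}{2} = 0.
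\end{align*}
Therefore the coefficient of $[x^{M-1}y^{M-2}]$ in $z(b)$ is zero, and the claim follows.

By the claim, the reduction of $\widetilde{\theta}$ modulo $y^M$ takes values in $\Sigma^sH^*(A)$. Since $P_s$ is free, this
reduction lifts to a homomorphism $\theta \colon P_s \to \Sigma^sH^*(BO(2))$. Theorem \ref{Tower} (b) shows that the
restriction of $\theta \cdot g$ to $A$ lifts to $E_{s+1}$.

Now let $s'>s$ and let $h \colon A \to E_{s'}$ be any map. By Lemma \ref{Vanishing} and Corollary \ref{Dimension}, both
$K_{s'}$ and $K_{s'+1}$ vanish below degree $s'+2M-2$. Consider the splitting
\[ \F_2[x,y]/(y^M) = \big( x\F_2[x] \otimes \F_2[y]/(y^M) \big) \oplus \F_2[y]/(y^M). \]
The component of $o(h)$ in the second summand is zero for degree reasons. By Lemma \ref{Extension}, $o(h)$ extends to a
homomorphism $\theta' \colon P_{s'} \to \Sigma^{s'}\F_2[x,y]/(y^M)$. The induced map $K_{s'} \to \Sigma^{s'}Q_M$ is also zero
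for degree reasons, so $\theta'$ takes values in $\Sigma^{s'}H^*(A)$. Then $\theta' \cdot h$ has the same projection to
$E_{s'-1}$ as $h$, and it lifts to $E_{s'+1}$. Repeating this step gives a lift of the restriction of $\theta \cdot g$ to
every stage of the tower, compatibly, and hence to $Y$.
\end{proof}

We can now prove the analogue of Proposition \ref{OddStep}.

\begin{proposition}
\label{TwoStep}
Let $j \geq 1$ and $M = 2^{j+1}$. If $k$ is divisible by $2^{2j-1}$, then there is a map $BO(2) \to E_{M-3}$ of class $kp_1$.
\end{proposition}

\begin{proof}
If $j=1$, the class $kp_1$ is zero modulo $2$. So its obstruction $K_1 \to H^*(BO(2))$ vanishes, and it lifts to $E_1$.

For the inductive step, let $k$ be even and let $g \colon BO(2) \to E_{M-3}$ have class $kp_1$. We construct a map to
$E_{2M-3}$ of class $4kp_1$. By Lemma \ref{Skeleton} we may assume that the restriction of $g$ to $S(ML_1)_{hO(2)}$ lifts
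to $Y$. For $0 \leq i \leq M$, set
\[ A_i = S\big(iL_1 \oplus (M-i)L_2\big)_{hO(2)}. \]
Then $A_0$ is the pullback of $S(ML_1)_{hO(2)}$ along $B\psi$, so the restriction of $g \circ B\psi$ to $A_0$ lifts to $Y$.
The squaring map $S(L_1) \to S(L_2)$ is equivariant. Applying it in one coordinate of the join gives a map
$A_{i+1} \to A_i$ over $BO(2)$ which has degree two on the fibre. By the Thom isomorphism,
$H^*(BO(2),A_i) \to H^*(BO(2),A_{i+1})$ is zero. Lemma \ref{Chain} shows that $g \circ B\psi$ lifts from $E_{M-3}$ to
$E_{2M-3}$.
\end{proof}

The next step is to impose the fusion of $SO(3)$ on the subgroup $D$. This costs nothing in the height of the tower.

\begin{proposition}
\label{Descent}
Let $k$ be even and $s \geq 1$. If there is a map $g \colon BO(2) \to E_s$ of class $kp_1$, then there is a map
$BSO(3) \to E_s$ of class $kp_1$.
\end{proposition}

\begin{proof}
We first recall the splitting of Mitchell--Priddy \cite{MiP} in cohomology. The ring $H^*(BSO(3))$ consists of the invariants
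of $GL_2(\F_2)$ in $\F_2[x,y]$. The group algebra of $GL_2(\F_2)$ is the product of $\F_2[\Z/2]$ and a matrix algebra. So
\[ \F_2[x,y] \cong \F_2[x,y]^{\Z/3} \oplus (\mathrm{St} \otimes I), \]
where $\mathrm{St}$ is the two-dimensional Steinberg module and $I$ is an unstable module. Taking invariants under the
transposition of $x$ and $y$ gives a splitting in $\Uu$
\[ H^*(BO(2)) = H^*(BSO(3)) \oplus I, \]
where $I$ is isomorphic to a direct summand of $\widetilde{H}^*(BD)$.

Let $g_t$ be the projection of $g$ to $E_t$. We show by induction that for $t \leq s-1$ there is a map
$h_t \colon BSO(3) \to E_t$ of class $kp_1$ whose restriction to $BO(2)$ is homotopic to $g_t$. This is clear for $t=0$.
Given $h_t$, its obstruction restricts to $o(g_t) = 0$, so it vanishes and $h_t$ has a lift $h_{t+1}$. For $t=s-1$ this is
the map that we want.

Suppose that $t+1 \leq s-1$. By Theorem \ref{Tower} (b), the map $g_{t+1}$ is obtained from the restriction of $h_{t+1}$ by the
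action of some $\theta \colon P_{t+1} \to \Sigma^{t+1}H^*(BO(2))$. We can absorb the component of $\theta$ in $H^*(BSO(3))$
into $h_{t+1}$, and so assume that $\theta$ takes values in $\Sigma^{t+1}I$. Then
\[ 0 = o(g_{t+1}) = o(h_{t+1}) + \theta_{|K_{t+2}}. \]
The two terms on the right take values in complementary summands, so both are zero. Hence $\theta$ factors through $K_{t+1}$,
and by Lemma \ref{Extension} it comes from a homomorphism $\phi \colon P_t \to \Sigma^{t+1}I$. If $t=0$, the class
$\phi(\iota)$ is annihilated by $\Sq^1$. It is then integral, since the torsion in $H^*(BO(2);\Z)$ has order two. By
Theorem \ref{Tower} (c), the restriction of $h_{t+1}$ is homotopic to $g_{t+1}$.
\end{proof}

\begin{theorem}
\label{theorem:two}
Let $j \geq 1$ and let $k$ be divisible by $2^{2j+1}$. Then there is a map $\HP^n \to Y_2$ of degree $k$ for every
$n < 3 \cdot 2^{j-1}$.
\end{theorem}

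\begin{proof}
Let $M = 2^{j+1}$, $s = M-3$ and $r = M/2$. By Propositions \ref{TwoStep} and \ref{Descent}, there is a map
$h \colon BSO(3) \to E_s$ of class $(k/4)p_1$. Let $G = S^3$. The map $BG \to BSO(3)$ pulls $p_1$ back to $4u$, so its
composition $g$ with $h$ has class $ku$.

The group $SO(3)$ acts freely on the $r$--fold join $SO(3)^{*r}$, and the quotient has dimension $4r-4 = 2s+2$. By
Corollary \ref{Dimension}, the restriction of $h$ to the Borel construction of this join lifts to $Y$. For $0 \leq i \leq r$,
set
\[ A_i = \big( G^{*i} * SO(3)^{*(r-i)} \big)_{hG}. \]
Then the restriction of $g$ to $A_0$ lifts to $Y$. The covering $G \to SO(3)$ in one coordinate gives maps
$A_{i+1} \to A_i$ over $BG$.

The Borel constructions of the $G$--spaces $G$ and $SO(3)$ are a point and $B\Z/2$. The ring $H^*(B\Z/2)$ is free over
$H^*(BG) = \F_2[u]$, with $1$ as a basis element. So $H^*(BG,*)$ and $H^*(BG,B\Z/2)$ are free $\F_2[u]$--modules. By the
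K\"unneth theorem, $H^*(BG,A_i)$ is the tensor product over $\F_2[u]$ of $i$ copies of the first module and $r-i$ copies of
the second. The map
\[ H^*(BG,B\Z/2) \longrightarrow H^*(BG,*) \]
is zero, because both $H^*(BG,*) \to H^*(BG)$ and $H^*(BG) \to H^*(B\Z/2)$ are injective. Therefore
$H^*(BG,A_i) \to H^*(BG,A_{i+1})$ is zero.

By Lemma \ref{Chain}, the map $g \colon \HP^\infty \to E_s$ lifts to $E_{s+r}$. If $n < 3 \cdot 2^{j-1}$, then
$4n \leq 3M-4 < 2(s+r)+3$. By Corollary \ref{Dimension}, the restriction of this lift to $\HP^n$ lifts to $Y$.
\end{proof}

\begin{remark}
The loss at the prime $2$ occurs only in the last step. Each application of $\psi$ in Proposition \ref{TwoStep} gains $M$
stages of the tower, whereas the covering $S^3 \to SO(3)$ gains only $M/2$ in our argument. A gain of $M$ stages there would
prove the remaining cases of the conjecture.
\end{remark}

%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%
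\section{Self-maps of $\HP^n$}
\label{section:global}
%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%%

We now assemble the results at the different primes. Sullivan \cite{Su} constructed self-maps of $Y_2$ of degree $\kappa^2$
for every unit $\kappa \in \Z_2$, and these take care of odd degrees at the prime $2$.

\begin{theorem}
\label{theorem:main}
Let $2^j \leq n < 2^{j+1}$ with $j \geq 1$, and let $k$ satisfy $C_1, \ldots, C_n$. Suppose that $k$ is odd, or that
$n < 3 \cdot 2^{j-1}$, or that $2^{2j+3}$ divides $k$. Then $k$ is the degree of a self-map of $\HP^n$.
\end{theorem}

\begin{proof}
We may assume that $k \neq 0$. By Lemma \ref{Arithmetic} and Theorem \ref{theorem:odd}, it is enough to find a map
$\HP^n \to Y_2$ of degree $k$. If $k$ is odd, it is the square of a unit of $\Z_2$ by Lemma \ref{Congruences}, and we restrict
Sullivan's map. If $k$ is even, the same lemma shows that $2^{2j+1}$ divides $k$. When $n < 3 \cdot 2^{j-1}$ we apply
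Theorem \ref{theorem:two}. When $2^{2j+3}$ divides $k$ we apply it with $j+1$ in place of $j$, which is possible since
$n < 3 \cdot 2^j$.
\end{proof}

\begin{corollary}
If $k$ is even and satisfies $C_1, \ldots, C_n$, then $4k$ is the degree of a self-map of $\HP^n$.
\end{corollary}

\begin{proof}
We may assume that $n \geq 2$ and $k \neq 0$. At an odd prime, $4$ is the square of a unit, so Lemma \ref{Congruences} and
Theorem \ref{theorem:odd} apply to $4k$ as they do to $k$. If $2^j \leq n < 2^{j+1}$, then $2^{2j+3}$ divides $4k$, and
Theorem \ref{theorem:two} applies at the prime $2$. The result follows from Lemma \ref{Arithmetic}.
\end{proof}

\begin{example}
The first new value of $n$ for which Theorem \ref{theorem:main} gives a complete answer is $n=8$. The least $v$ with
$16 < M_p(v)$ is $3$ for $p=3$, it is $2$ for $p=5,7$, it is $1$ for $p=11,13$, and it is $0$ for $p \geq 17$. Hence an
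integer $k$ is the degree of a self-map of $\HP^8$ if and only if both of the following conditions hold.
\begin{enumerate}
\item Either $k \equiv 1$ modulo $8$, or $k \equiv 0$ modulo $2^7$.
\item The integer $k$ is a square modulo $3^3 \cdot 5^2 \cdot 7^2 \cdot 11 \cdot 13$.
\end{enumerate}
\end{example}

\begin{thebibliography}{99}

\bibitem{Ad} J. F. Adams, \emph{A periodicity theorem in homological algebra}, Proc. Cambridge Philos. Soc. \textbf{62}
(1966), 365--377.

\bibitem{AC} M. Arkowitz and C. R. Curjel, \emph{On maps of H-spaces}, Topology \textbf{6} (1967), 137--148.

\bibitem{CCM} J. Cantarero, N. Castellana and L. Morales, \emph{Vector bundles over classifying spaces of $p$--local finite
groups and Benson--Carlson duality}, arXiv preprint, 2017.

\bibitem{Cu} E. B. Curtis, \emph{Some nonzero homotopy groups of spheres}, Bull. Amer. Math. Soc. \textbf{75} (1969),
541--544.

\bibitem{FG} S. Feder and S. Gitler, \emph{Mappings of quaternionic projective spaces}, Bol. Soc. Mat. Mexicana (2)
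\textbf{18} (1973), 33--37.

\bibitem{GS} D. L. Gon\c{c}alves and M. Spreafico, \emph{Quaternionic line bundles over quaternionic projective spaces},
Math. J. Okayama Univ. \textbf{48} (2006), 87--101.

\bibitem{Gr} G. Granja, \emph{Self maps of $\HP^n$ via the unstable Adams spectral sequence}, arXiv preprint.

\bibitem{HM} J. R. Harper and H. R. Miller, \emph{Looping Massey--Peterson towers}, Advances in homotopy theory, London Math.
Soc. Lecture Note Ser., vol. 139, Cambridge Univ. Press, 1989, pp. 69--86.

\bibitem{L} J. Lannes, \emph{Sur les espaces fonctionnels dont la source est le classifiant d'un $p$-groupe ab\'elien
\'el\'ementaire}, Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{75} (1992), 135--244.

\bibitem{MaP} W. S. Massey and F. P. Peterson, \emph{The mod $2$ cohomology structure of certain fibre spaces}, Mem. Amer.
Math. Soc. \textbf{74} (1967).

\bibitem{M1} C. A. McGibbon, \emph{Self-maps of projective spaces}, Trans. Amer. Math. Soc. \textbf{271} (1982), 325--346.

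\bibitem{M2} C. A. McGibbon, \emph{Multiplicative properties of power maps. II}, Trans. Amer. Math. Soc. \textbf{274} (1982),
479--508.

\bibitem{Me} D. M. Meyer, \emph{$\Z/p$-equivariant maps between lens spaces and spheres}, Math. Ann. \textbf{312} (1998),
197--214.

\bibitem{MiP} S. A. Mitchell and S. B. Priddy, \emph{Symmetric product spectra and splittings of classifying spaces}, Amer.
J. Math. \textbf{106} (1984), 219--232.

\bibitem{R} D. C. Ravenel, \emph{Complex cobordism and stable homotopy groups of spheres}, Academic Press, 1986.

\bibitem{Sc} L. Schwartz, \emph{Unstable modules over the Steenrod algebra and Sullivan's fixed point set conjecture},
University of Chicago Press, 1994.

\bibitem{Se} P. Selick, \emph{Odd primary torsion in $\pi_k(S^3)$}, Topology \textbf{17} (1978), 407--412.

\bibitem{St} S. Stolz, \emph{The level of real projective spaces}, Comment. Math. Helv. \textbf{64} (1989), 661--674.

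\bibitem{Su} D. Sullivan, \emph{Geometric topology: localization, periodicity and Galois symmetry. The 1970 MIT notes},
$K$-Monographs in Mathematics, vol. 8, Springer, 2005.

\end{thebibliography}

\end{document}
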